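\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathpazo,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\let\eps\varepsilon

\begin{document}

\title{Point Location among Algebraic Hypersurfaces\\ with Polynomial Depth and Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agarwal, Aronov, Ezra, and Zahl showed how to locate a point among $n$ algebraic hypersurfaces of degree $b$ in $\RR^d$ with $O(\log n)$ sign tests, when $b$ and $d$ are constants. When $b$ and $d$ vary, the known methods use either exponentially many tests, or tests whose degree is exponential in $d$ or linear in $n$. We prove that none of this is necessary. Every such arrangement, with arbitrary real coefficients, has a point-location tree of depth $O(d^3\log b\log n)$ whose tests have degree $O(bd\log b)$. This extends the polynomial-depth decision trees of Meyer auf der Heide and Meiser from hyperplanes to hypersurfaces of any degree. We also prove a polynomial partitioning theorem in which the degree is linear in the dimension. With its help we obtain depth $O(d\log n+d^4\log^2(bd))$, which is optimal for large $n$, using tests of degree $O((bd)^{1+\eps})$.

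We present four applications: point-enclosure queries, ray-shooting queries, cuttings of size $(bdr)^{O(d)}$, and decision trees of polynomial depth and degree for nonlinear NP-hard problems, such as testing general position in unbounded dimension.
\end{abstract}

\section{Introduction}

Agarwal, Aronov, Ezra, and Zahl~\cite{AAEZ} made Guth's polynomial partitioning theorem~\cite{Guth} algorithmic. Their first application was a data structure that answers point-enclosure queries among $n$ semi-algebraic sets in $\RR^d$ in $O(\log n)$ time. Its query procedure learns about the query point by testing signs of polynomials, so it is an \emph{algebraic decision tree}. The dimension and the degrees of the input polynomials are treated there as constants. For hyperplanes, a celebrated line of work shows that the dimension need not be constant. We prove the corresponding statement for algebraic hypersurfaces.

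Let $\F$ be a set of $n$ real polynomials of degree at most $b$ in $d$ variables. A tree \emph{locates points in $\F$} if its tests determine the sign of every member of $\F$ at the query point. Its two basic parameters are its \emph{depth} and its \emph{degree}, the largest degree of a tested polynomial. We ask whether both can be polynomial in $d$, $b$, and $\log n$. The typical case to keep in mind has $n$ exponential in $d$ and $b$ polynomial in $d$, as for the maximal minors of a matrix of variables.

In this paper $b$ and $d$ are \emph{not} constants. The constants in $O(\cdot)$ are absolute, except that they may depend on a fixed $\eps\in(0,1]$. Logarithms are binary. We assume $b,n\ge2$, which loses nothing since they serve as upper bounds.

\paragraph{Related work.}
For hyperplanes, Meyer auf der Heide~\cite{MadH} constructed linear decision trees of polynomial depth for the knapsack problem. Meiser~\cite{Meiser} obtained depth polynomial in $d$ and $\log n$ for arbitrary real hyperplanes. Ezra and Sharir~\cite{ES} made the dependence on $d$ nearly quadratic, and Hopkins, Kane, Lovett, and Mahajan~\cite{HKLM} made it nearly linear for randomized trees. Kane, Lovett, and Moran~\cite{KLM} gave nearly optimal trees with sparse tests for $k$-SUM.

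Three approaches are known for hypersurfaces.
\begin{itemize}
\item \emph{Linearization} treats each monomial as a new variable. The tests have degree $b$, but the depth bound is at least $\binom{b+d}{d}$, which is exponential in $\min\{b,d\}$.
\item \emph{Decomposition and partitioning} methods~\cite{CEGS,AAEZ} give depth $O(\log n)$ for fixed $b$ and $d$. Their degree bounds are at least exponential in $d$. For example, the cells of a partition of degree $D$ are described in~\cite{AAEZ} by polynomials of degree $D^{O(d^3)}$.
\item Grigoriev~\cite{Grigoriev} attained the optimal depth $O(d\log(bn))$ by testing \emph{products} of many input polynomials. The degree is of order $bn$.
\end{itemize}
To our knowledge, no earlier construction keeps both parameters polynomial. See~\cite{Koiran} for the role of point location in real complexity theory, and~\cite{CS,CZ} for recent uses of algebraic decision trees in computational geometry.

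\paragraph{Our results.}
Our main result (Theorem~\ref{thm:main}) is that points can always be located in $\F$ by a tree of
\[
\text{depth } O(d^3\log b\log n)\qquad\text{and}\qquad\text{degree } O(bd\log b).
\]
There is no assumption of general position, and none on the size or precision of the coefficients or of the query point.

The proof does not use partitioning. We consider all products of about $d\log b$ members of $\F$, and guess their signs and their ratios at the query point. One sum-of-squares test can verify the signs of a whole class of products whose ratios have been guessed accurately. The products span a space of comparatively small dimension, which forces the number of classes to grow slowly with the number of factors. Multiplication by a member of $\F$ then carries the classes at one level onto a constant fraction of those at the next. Consequently, an error in the sign of even \emph{one} member of $\F$ shows up in a constant fraction of the classes.

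Our second result is a partitioning theorem for high dimensions (Theorem~\ref{thm:partition}). For any $r\ge2$, a tree of depth $O(d\log(bdr))$ and degree $O(bdr)$ divides $\RR^d$ into regions whose connected components are each crossed by at most $n/r$ of the hypersurfaces. The partitions in~\cite{Guth,AAEZ,TY} have sharper bounds on the number of cells in fixed dimension, but come with no polynomial bound in $d$ on the degree. Combining our two results, we locate points with
\[
\text{depth } O\bigl(d\log n+d^4\log^2(bd)\bigr)\qquad\text{and}\qquad\text{degree } O\bigl((bd)^{1+\eps}\bigr)
\]
(Theorem~\ref{thm:optimal}). Since $n$ hyperplanes can have $(n/d)^d$ sign vectors, this depth is optimal whenever $\log n\ge d^3\log^2(bd)$.

Several ingredients come from earlier work. Guessing by majority vote is the halving method of learning theory~\cite{Littlestone,Hegedus}. Measuring progress by the number of surviving sign conditions goes back to Fredman~\cite{Fredman}; see also~\cite{CZ}. A pigeonhole argument on subset sums plays a role in~\cite{KLM} related to that of our products. Forster's isotropic position~\cite{Forster} was used for point location among hyperplanes in~\cite{KLM2,HKLM}; we use its version for subspaces~\cite{BCCT}, together with random hyperplane tessellations in the spirit of~\cite{PV}.

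Section~\ref{sec:app} contains the following applications.
\begin{description}
\item[\textit{Point-enclosure queries.}] The queries of~\cite{AAEZ} can be answered with $O(d\log n+d^4\log^2(bd))$ tests of degree $O((bd)^{1+\eps})$.
\item[\textit{Ray-shooting queries.}] The same number of tests, of degree polynomial in $b$ and $d$, suffices for shooting a ray in any direction.
\item[\textit{Cuttings.}] The arrangement has a $(1/r)$-cutting with $(bdr)^{O(d)}$ connected cells.
\item[\textit{Nonlinear NP-hard problems.}] Any problem governed by exponentially many polynomials of polynomial degree has trees of polynomial depth and degree. An example is deciding whether a set of vectors is in general position.
\end{description}

These are bounds on the number and the degree of the tests. The trees are nonuniform, and a tested polynomial may have exponentially many terms. We do not claim a query algorithm with polynomially many arithmetic operations.

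\section{Preliminaries}

\subsection{Sign conditions and decision trees}

An \emph{algebraic decision tree} is a finite ternary tree whose internal nodes are labeled by polynomials in $\RR[x_1,\ldots,x_d]$. A point travels down from the root, branching at each node according to the sign of the label. The \emph{region} of a node is the set of points that reach it. Thus a tree locates points in $\F$ if every $f\in\F$ has constant sign on the region of every leaf. We may discard the zero polynomial from $\F$.

A \emph{sign condition} on a family of polynomials assigns a sign in $\{-1,0,1\}$ to each of them. Its \emph{realization} is the set of points where these signs are attained. We use the Milnor--Thom bound in the following form.

\begin{proposition}[\cite{BPR05}]\label{prop:MT}
For $s\ge1$ polynomials of degree at most $t\ge1$ on $\RR^d$, the realizations of all sign conditions have in total at most $\sum_{j\le d}\binom sj4^j\,t(2t-1)^{d-1}\le(10st)^d$ connected components.
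\end{proposition}

\subsection{Sampling and isotropic position}

The next two results are needed only in Section~\ref{sec:partition}. The first is a special case of the $\eps$-net theorem~\cite{HW}; see also~\cite[Chapter~10]{Matousek}.

\begin{proposition}\label{prop:net}
Let $\mu$ be a Borel probability measure on a Euclidean space, and consider a semi-algebraic family of subsets with VC dimension at most $\Delta\ge1$. There is a set of $O(\Delta)$ points that meets every member of the family of measure at least $1/4$.
\end{proposition}

The second is due to Bennett, Carbery, Christ, and Tao. In their terminology, it says that a simple Brascamp--Lieb datum is equivalent to a geometric one.

\begin{proposition}[\cite{BCCT}]\label{prop:BL}
Let $B_1,\ldots,B_m$ be linear maps defined on a real vector space $V$ of finite positive dimension, and let $\kappa>0$. Suppose that $\sum_i\dim B_iV=\kappa\dim V$, and that $\sum_i\dim B_iV'>\kappa\dim V'$ for every subspace $0\ne V'\ne V$. Then $V$ has an inner product for which $\sum_i\Pi_i=\kappa I$, where $\Pi_i$ is the orthogonal projection onto $(\ker B_i)^\perp$.
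\end{proposition}

\section{A Tree of Polynomial Depth and Degree}\label{sec:main}

We first show that the ratios forced by linear dependence among products lie near a small set of constants. We use these constants to divide $\RR^d$ into \emph{types}. We then show that three tests always eliminate a constant fraction of either the remaining types or the remaining sign vectors.

Let $J$ be the least positive integer with $2^J>2\binom{bJ+d}{d}$. For $J=td$ the binomial coefficient is at most $(e(bt+1))^d$, so $J=O(d\log b)$. Put
\[
K=bJ,\qquad N=\binom{K+d}{d},\qquad M=(n+1)^J .
\]
Let $G_j$ be the set of products of at most $j$ members of $\F$, with repetitions allowed, and put $G=G_J$. Then $\{1\}=G_0\subset G_1\subset\cdots\subset G_J$. The set $G$ has at most $M$ members, each of degree at most $K$, and they span a space of dimension at most $N$. We have
\begin{equation}\label{eq:param}
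2N<2^J\qquad\text{and}\qquad \log(KM)=O(J\log n),
\end{equation}
the latter because $K<2^J$.

\subsection{Critical ratios}

Any $N+1$ members of $G$ are linearly dependent. At each point, two terms of the dependence must be comparable in size, which pins down the ratio of two of the members. There are far too many dependences to list, but a short list of ratios serves for all points at once.

\begin{lemma}\label{lem:critical}
There is a set $\Gamma$ of $(KM)^{O(d)}$ positive numbers, containing $1$ and closed under inversion, with the following property. For every $x\in\RR^d$, any $N+1$ members of $G$ that do not vanish at $x$ include two distinct members $g,g'$ such that $|g'(x)/g(x)|$ is within a factor $2M^2$ of an element of $\Gamma$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:MT}, there are at most $(10MK)^d$ possibilities for the set $G'=\{g\in G: g(x)\ne0\}$. Fix one, and let $X$ be the set of points that give rise to it. Let $E$ be the span of $G'$. For $x\in X$ define
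\[
W_x=\bigl\{(\phi(g)/g(x))_{g\in G'}:\ \phi\text{ a linear functional on }E\bigr\}\subset\RR^{G'},
\]
and let $P_x$ be the orthogonal projection onto $W_x$.

Let $A$ be the matrix whose rows are the coordinates of the members of $G'$ in a basis of $E$. Multiply row $g$ by $\prod_{g'\in G'\setminus\{g\}}g'(x)$ to obtain $A_x$. This matrix has full column rank, its column space is $W_x$, and its entries are polynomials in $x$ of degree at most $KM$. Hence the entries of $P_x=A_x(A_x^{\mathsf T}A_x)^{-1}A_x^{\mathsf T}$ are quotients of polynomials of degree at most $2KM^2$, with a denominator that is positive on $X$. Compare each entry with all multiples of $1/(4M^2)$ in $[-1,1]$. By Proposition~\ref{prop:MT}, the outcomes divide $X$ into $(KM)^{O(d)}$ classes. For $x,y$ in the same class, $\|P_x-P_y\|\le1/(4M)$ in the operator norm.

Fix a class and a point $y$ in it. Choose a basis $B\subset G'$ of $E$ that maximizes the absolute determinant of $(h/h(y))_{h\in B}$. By Cramer's rule, each $g/g(y)$ with $g\in G'$ is a combination of these vectors with coefficients in $[-1,1]$. Writing $w_B$ for the restriction of $w$ to the coordinates in $B$, we obtain $\|w\|\le M\|w_B\|$ for all $w\in W_y$. Now let $x$ be any point of the class, and let $w\in W_x$ be a unit vector. Then $\|w-P_yw\|\le1/(4M)$ and $\|P_yw\|\ge3/4$, so $\|w_B\|\ge 3/(4M)-1/(4M)$. Therefore
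\begin{equation}\label{eq:cond}
\|w\|\le2M\|w_B\|\qquad\text{for all }w\in W_x .
\end{equation}

Write $g=\sum_{h\in B}c_{gh}h$; the coefficients do not depend on $x$. Apply \eqref{eq:cond} to the functional with $\phi(h)=h(x)$ that vanishes on $B\setminus\{h\}$. This gives $|c_{gh}h(x)/g(x)|\le2M$ for all $g\in G'$ and $h\in B$. On the other hand, $\sum_h c_{gh}h(x)/g(x)=1$. So every $g\in G'$ has a partner $h\in B$ with
\[
1/M\le|c_{gh}h(x)/g(x)|\le2M .
\]
Since $|B|\le N$, among any $N+1$ members of $G'$ there are two, $g$ and $g'$, with the same partner $h$. Then $|g'(x)/g(x)|$ is within a factor $2M^2$ of $|c_{g'h}/c_{gh}|$. Let $\Gamma$ consist of $1$ and all such quotients of nonzero coefficients, over all $G'$ and all classes.
\end{proof}

We call a positive number \emph{critical} if it is within a factor $2M^2$ of an element of $\Gamma$.

\subsection{Types}

Put
\[
\xi=\frac1{200M^2},\qquad \delta=\frac1{15M},\qquad q=1+\delta,
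\]
so that $\delta^2<\xi$. Let $\Lambda$ be the set of powers $q^i$, $i\in\mathbb Z$, that are within a factor $4M^2/\delta$ of an element of $\Gamma$. It contains $1$, is closed under inversion, and has size $(KM)^{O(d)}$.

The points of $\Lambda$ and the components of $(0,\infty)\setminus\Lambda$ are called \emph{pieces}. A piece is \emph{narrow} if it has the form $\{q^i\}$ or $(q^i,q^{i+1})$, and \emph{wide} otherwise. Inversion maps narrow pieces to narrow pieces and wide pieces to wide pieces.

\begin{lemma}\label{lem:wide}
If $(\alpha,\beta)$ is a wide piece, where $0\le\alpha<\beta\le\infty$, then $(\delta\alpha,\beta/\delta)$ contains no critical number.
\end{lemma}

\begin{proof}
Otherwise some $t\in(\alpha,\beta)$ is within a factor $1/\delta$ of a critical number, hence within a factor $2M^2/\delta$ of an element of $\Gamma$. Since $q\le2$, the consecutive powers with $q^i\le t<q^{i+1}$ both belong to $\Lambda$. The piece containing $t$ is then narrow.
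\end{proof}

For $g\in G$, let $H(g)$ consist of $0$ and the polynomials
\[
\pm g'/\lambda-g\quad\text{and}\quad \delta g'/\lambda\qquad(g'\in G,\ \lambda\in\Lambda).
\]
Let $\E$ be the family of all polynomials
\[
g,\qquad g'^2-\lambda^2g^2,\qquad h^2-i\xi g^2,
\]
where $g,g'\in G$, $\lambda\in\Lambda$, $h\in H(g)$, and $i=1,\ldots,1/\xi$. A \emph{type} is a nonempty realization of a sign condition on $\E$. The family $\E$ has $(KM)^{O(d)}$ members of degree at most $2K$. By Proposition~\ref{prop:MT},
\begin{equation}\label{eq:types}
\text{the number of types is }(KM)^{O(d^2)} .
\end{equation}

For $g\in G$ and $h\in H(g)$, define $u_{h,g}(x)=\min\{1,h(x)^2/g(x)^2\}$, with the value $1$ if $g(x)=0$. Let $\hat u_{h,g}$ be $u_{h,g}$ rounded down to a multiple of $\xi$. The type of $x$ determines the signs of all members of $G\supset\F$, the piece containing $|g'(x)/g(x)|$ whenever $g(x)g'(x)\neq0$, and all the values $\hat u_{h,g}(x)$.

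\subsection{One round of tests}

Consider a node of a partially built tree. A type is \emph{live} if it meets the region of the node. Let $\T$ be the set of live types, and let $\Sigma$ be the set of sign vectors of $\F$ attained in the region. We have $|\Sigma|\le|\T|$, and neither set can grow along a path down the tree.

\begin{lemma}\label{lem:round}
If $|\Sigma|\ge2$, then we can attach to the node a subtree of depth at most $3$ and degree at most $2K$, such that at each of its leaves $|\T|$ or $|\Sigma|$ has dropped to at most $99\%$ of its present value.
\end{lemma}

\begin{proof}
All percentages below refer to the live types. In each of the first three steps we either find a single test that proves the lemma, or learn something about the live types.

\medskip\noindent\textit{Step 1: the majority guess.}
If some $e\in\E$ has no sign that is shared by at least $99\%$ of the types, we test $e$ and are done. So assume that every $e\in\E$ has such a sign, denoted $e^*$. Any three of these signs are attained simultaneously, so $(fg)^*=f^*g^*$ for $f\in\F$ and $g\in G_{J-1}$. Put
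\[
G_j^*=\{g\in G_j: g^*\ne0\},\qquad G^*=G_J^* .
\]

For $g,g'\in G^*$ there is a piece $\pi(g,g')$ such that, on at least $96\%$ of the types,
\begin{equation}\label{eq:guess}
g\text{ and }g'\text{ have the signs }g^*\text{ and }g'^*,\quad\text{and}\quad|g'/g|\in\pi(g,g').
\end{equation}
Indeed, if $(g'^2-\lambda^2g^2)^*=0$ for some $\lambda\in\Lambda$, take $\{\lambda\}$. Otherwise take the interval that ends at the least $\lambda$ for which this sign is negative, or the last interval if there is no such $\lambda$. In both cases \eqref{eq:guess} follows from at most four majority signs.

Any two statements of the form \eqref{eq:guess} hold simultaneously at some point. Hence $\pi(g,g')$ is unique, $\pi(g',g)$ is its inverse, $\pi(g,g)=\{1\}$, and
\begin{equation}\label{eq:mult}
\pi(fg,fg')=\pi(g,g')\qquad\text{for }g,g'\in G^*_{J-1}\text{ and }f\in\F\text{ with }f^*\ne0 .
\end{equation}
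We say that $g$ and $g'$ are \emph{tied} if $\pi(g,g')$ is narrow. This relation is reflexive and symmetric. A subset of $G^*$ is \emph{independent} if no two distinct members of it are tied.

\medskip\noindent\textit{Step 2: the zero test.}
List the members $f$ of $\F$ with $f^*=0$ as $f_1,\ldots,f_m$. The sign of $f_1^2+\cdots+f_l^2$ is determined by the type. The percentage of types on which it is positive is $0$ for $l=0$, and grows by at most one point when $l$ increases by one. If it ever reaches $10\%$, then at the first such $l$ it lies between $10\%$ and $11\%$. We test that sum and are done. So assume that the \emph{zero test}
\[
f_1^2+\cdots+f_m^2=0
\]
is passed on at least $90\%$ of the types.

\medskip\noindent\textit{Step 3: the star tests.}
Fix $g\in G^*$. With each $g'\in G^*$ we associate a polynomial $h(g,g')\in H(g)$, as follows.
\begin{itemize}
\item If $\pi(g,g')$ is $\{q^i\}$ or $(q^i,q^{i+1})$, then $h(g,g')=g^*g'^*\,g'/q^i-g$.
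\item If $\pi(g,g')$ is a wide piece $(\alpha,\beta)$, then $h(g,g')=\delta g'/\beta$. This means $0$ if $\beta=\infty$.
\end{itemize}
Wherever \eqref{eq:guess} holds, we have $|h(g,g')|\le\delta|g|$, and hence $\hat u_{h(g,g'),g}=0$. List these polynomials as $h_1,\ldots,h_s$, where $1\le s\le M$, and put
\[
U_l=\sum_{i\le l}u_{h_i,g},\qquad \hat U_l=\sum_{i\le l}\hat u_{h_i,g}.
\]
The type determines $\hat U_l$, and $\hat U_l\le U_l<\hat U_l+M\xi$.

Divide $[0,1)$ into $200M$ windows of the form $[\theta-M\xi,\theta)$. For each $l$, fewer than $100$ windows contain the value $\hat U_l$ for more than $1\%$ of the types. So we can fix $\theta\in(0,1]$ such that, for every $l=1,\ldots,s$, the window $[\theta-M\xi,\theta)$ contains $\hat U_l$ for at most $1\%$ of the types. Consider the test
\begin{equation}\label{eq:star}
h_1^2+\cdots+h_l^2<\theta g^2 .
\end{equation}
Since $\theta\le1$, a point passes it if and only if $U_l<\theta$. Call a type \emph{high} if $\hat U_l\ge\theta$, and \emph{low} if $\hat U_l<\theta-M\xi$. All points of a high type fail the test, and all points of a low type pass it.

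No type is high for $l=0$. The percentage of high types grows by at most four points when $l$ increases by one, because each term of $\hat U_l$ vanishes on at least $96\%$ of the types. If it ever reaches $10\%$, then at the first such $l$ at least $10\%$ of the types are high and at least $85\%$ are low. We perform that test and are done.

We may therefore assume the following for every $g\in G^*$: the test \eqref{eq:star} with $l=s$, which we call the \emph{star test of $g$}, is passed throughout at least $89\%$ of the types. A point that passes it satisfies
\begin{equation}\label{eq:pass}
|h(g,g')|<|g|\qquad\text{for all }g'\in G^* .
\end{equation}

\medskip\noindent\textit{Step 4: independent sets are small.}
Let $I\subset G^*$ be independent. By averaging, some point $x$ passes the star tests of at least half of the members of $I$. By \eqref{eq:pass}, these members do not vanish at $x$. Let $g,g'$ be two of them, and let $(\alpha,\beta)$ be the wide piece $\pi(g,g')$. Applying \eqref{eq:pass} to $g$ and to $g'$ gives
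\[
\delta\alpha<|g'(x)/g(x)|<\beta/\delta .
\]
By Lemma~\ref{lem:wide} this ratio is not critical. Lemma~\ref{lem:critical} now shows that $|I|\le2N$.

Let $a_j$ be the largest size of an independent subset of $G_j^*$. We have $a_0=1$, and $a_J\le2N<2^J$ by \eqref{eq:param}. Hence there is an index $j<J$ with
\[
a_{j+1}<2a_j .
\]
Fix independent sets $I_0\subset G_j^*$ and $I\subset G^*_{j+1}$ of sizes $a_j$ and $a_{j+1}$.

\medskip\noindent\textit{Step 5: exposing wrong sign vectors.}
Let $\sigma^*=(f^*)_{f\in\F}$. A vector $\sigma\in\Sigma$ determines a sign $\sigma(g)$ for each product $g\in G$. Call $g\in G^*$ \emph{wrong} for $\sigma$ if $\sigma(g)\ne g^*$. We say that $g\in I$ \emph{exposes} $\sigma$ if either $\sigma$ is nonzero on one of $f_1,\ldots,f_m$, or $g$ is tied to a product that is wrong for $\sigma$.

We claim that every $\sigma\in\Sigma\setminus\{\sigma^*\}$ is exposed by at least a quarter of the members of $I$. This is clear if $\sigma$ is nonzero on one of $f_1,\ldots,f_m$. Otherwise there is $f\in\F$ with $f^*\ne0$ and $\sigma(f)\ne f^*$. For each $g\in I_0$, at least one of $g$ and $fg$ is wrong for $\sigma$. By \eqref{eq:mult}, both $I_0$ and $fI_0$ are independent subsets of $G^*_{j+1}$ of size $a_j$. So one of them contains a set $W$ of at least $a_j/2>|I|/4$ wrong products. Let $I'$ be the set of members of $I$ that are tied to a member of $W$. Then $(I\setminus I')\cup W$ is a disjoint union, and it is an independent subset of $G_{j+1}^*$. Since $I$ has the largest possible size, $|I'|\ge|W|$. This proves the claim.

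As $|\Sigma|\ge2$, at least half of the vectors in $\Sigma$ differ from $\sigma^*$. By the claim, some $g\in I$ exposes at least $|\Sigma|/8$ vectors. We perform three tests: the zero test, the sign of $g$, and the star test of $g$.

If the zero test or the star test fails, or if the sign of $g$ is not $g^*$, then at most $11\%$ of the types remain live. Otherwise, consider any $g'$ tied to $g$. By \eqref{eq:pass}, $g^*g'^*g'$ has the same sign as $g$, so $g'$ has the sign $g'^*$. Moreover $f_1,\ldots,f_m$ vanish. Thus no vector exposed by $g$ survives, and $|\Sigma|$ drops by a factor of at least $7/8$. All the tests have degree at most $2K$.
\end{proof}

Starting from the root, we apply Lemma~\ref{lem:round} until $|\Sigma|\le1$ at every leaf. Each round multiplies $|\T|\cdot|\Sigma|$ by at most $0.99$. By \eqref{eq:types} and \eqref{eq:param}, the number of rounds along any path is $O(d^2\log(KM))=O(d^2J\log n)$. The degree is at most $2bJ$, and $J=O(d\log b)$. This proves our main result.

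\begin{theorem}\label{thm:main}
Let $\F$ be a set of at most $n$ real polynomials of degree at most $b$ in $d$ variables. There is an algebraic decision tree of depth $O(d^3\log b\log n)$ and degree $O(bd\log b)$ that locates points in $\F$.
\end{theorem}

\section{Partitioning in High Dimensions}\label{sec:partition}

We now reduce the coefficient of $\log n$ in the depth to $O(d)$. We say that a polynomial \emph{crosses} a set if its sign is not constant there.

\paragraph{One stage of the partition.}
Once $k$ is much larger than $bd$, the multiples of a polynomial of degree $b$ occupy almost all dimensions of the space of polynomials of degree $k$. We exploit this for all members of $\F$ at once, through a suitable inner product.

\begin{theorem}\label{thm:partition}
Let $\F$ be a set of polynomials of degree at most $b$ on $\RR^d$, let $r\ge2$, and put $k=\lceil2bdr\rceil$. There is an algebraic decision tree of depth $O(d\log k)$ and degree at most $2k$ with the following property. Each leaf has a list of at most $|\F|/r$ members of $\F$, and no other member crosses any connected subset of the region of the leaf.
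\end{theorem}

\begin{proof}
\textit{The inner product.}
For a vector space $V$ of polynomials and $f\in\F$, let $V_f$ be the subspace of multiples of $f$ in $V$, and let $c_f(V)=\dim V-\dim V_f$. If $V$ consists of all polynomials of degree at most $k$, then
\[
\frac{\dim V_f}{\dim V}\ \ge\ \prod_{i=1}^d\frac{k-b+i}{k+i}\ \ge\ 1-\frac{bd}{k}\ \ge\ 1-\frac1{2r}.
\]
We can therefore choose a nonzero space $V$ of polynomials of degree at most $k$, of least possible dimension, such that
\[
\kappa:=\frac1{\dim V}\sum_{f\in\F}c_f(V)\le\frac{|\F|}{2r}.
\]
By minimality, $\sum_fc_f(V')>\kappa\dim V'$ for every subspace $0\ne V'\ne V$. Apply Proposition~\ref{prop:BL} to the quotient maps $V\to V/V_f$. We obtain an inner product on $V$ with
\begin{equation}\label{eq:iso}
\sum_{f\in\F}\Pi_f=\kappa I,
\end{equation}
where $\Pi_f$ is the orthogonal projection onto $V_f^\perp$. If $\kappa=0$, any inner product has this property.

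\smallskip\noindent\textit{The tests.}
Order the multi-indices $\alpha$ with $|\alpha|\le k$ by total degree, breaking ties arbitrarily, and denote the order by $\prec$. Define $v_\alpha(x)\in V$ by
\[
\langle v_\alpha(x),p\rangle=\partial^\alpha p(x)\qquad\text{for all }p\in V .
\]
Since $V\ne0$, for each $x$ there is a first $\alpha$ with $v_\alpha(x)\ne0$. The tree finds it by binary search, testing the polynomials $\sum_{\beta\preceq\gamma}\|v_\beta(x)\|^2$. This takes $O(d\log k)$ tests of degree at most $2k$.

Fix this $\alpha$. For $x,y\in\RR^d$ consider the set
\[
R_{x,y}=\{p\in V:\ \partial^\alpha p(x)\cdot\partial^\alpha p(y)<0\}.
\]
By Proposition~\ref{prop:MT}, these sets have at most $(10zk)^{2d}$ traces on any $z$ elements of $V$. As $k\ge d$, their VC dimension is $O(d\log k)$. If $v_\alpha(x)$ and $v_\alpha(y)$ are nonzero and form an angle $\varphi$, then $R_{x,y}$ has standard Gaussian measure $\varphi/\pi$. By Proposition~\ref{prop:net}, there are $p_1,\ldots,p_L\in V$, with $L=O(d\log k)$, that meet every $R_{x,y}$ with $\varphi\ge\pi/4$. The tree tests $\partial^\alpha p_1,\ldots,\partial^\alpha p_L$ and stops.

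\smallskip\noindent\textit{The lists.}
Let $R$ be the nonempty region of a leaf. All points of $R$ have the same first index $\alpha$, and the vectors $v_\alpha(x)$, $x\in R$, form pairwise angles less than $\pi/4$. Let $v$ be the unit vector in the direction of one of them. The list of the leaf consists of all $f$ with $\|\Pi_fv\|^2\ge1/2$. By \eqref{eq:iso}, it has at most $2\kappa\le|\F|/r$ members.

Suppose that $f$ crosses a connected set $C\subset R$. Then $f$ vanishes somewhere on $C$ but not everywhere. So there is a point $x_0\in C$ with $f(x_0)=0$ that is a limit of points $x\in C$ with $f(x)\ne0$. Let $p=fw\in V_f$. At each such $x$ we have $\partial^\beta p(x)=0$ for all $\beta\prec\alpha$. By Leibniz's rule and induction along the order, $\partial^\beta w(x)=0$ for all $\beta\prec\alpha$. By continuity the same holds at $x_0$. Leibniz's rule then gives
\[
\partial^\alpha p(x_0)=f(x_0)\,\partial^\alpha w(x_0)=0 .
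\]
Thus the nonzero vector $v_\alpha(x_0)$ lies in $V_f^\perp$. Its angle with $v$ is less than $\pi/4$, so $f$ is on the list.
\end{proof}

\paragraph{Optimal depth.}
Iterating this partition does not by itself locate the query point. A region may have exponentially many connected components, with different sign vectors, and the usual descriptions of these components have exponential degree. Theorem~\ref{thm:main} is what allows us to tell their sign vectors apart.

Put $r=2(bd)^\eps$, so that $k=O((bd)^{1+\eps})$ and $\log k=O(\log r)$. Apply Theorem~\ref{thm:partition} to $\F$, then to the list of each leaf, and so on. After at most $1+\log n/\log r$ stages all lists are empty. The resulting tree has depth
\[
D=O\bigl(d\log n+d\log(bd)\bigr),
\]
and no member of $\F$ crosses a connected component of the region of a leaf.

The region of a leaf realizes a sign condition on at most $D$ polynomials of degree at most $2k$. By Proposition~\ref{prop:MT} it has at most $Q=(20kD)^d$ components, so at most $Q$ sign vectors of $\F$ occur in it. Choose fewer than $Q$ members of $\F$ whose signs distinguish these vectors. This can be done greedily, since each new polynomial can be chosen to split a class of vectors not yet distinguished. Attach to the leaf the tree of Theorem~\ref{thm:main} for the chosen polynomials. Its degree is $O(bd\log b)=O((bd)^{1+\eps})$, and its depth is
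\[
O(d^3\log b\log Q)=O\bigl(d^4\log b\,(\log(bd)+\log\log(2n))\bigr).
\]
The inequality $X\ln t\le t+X\ln X$, with $X=d^3\log b$ and $t=\log(2n)$, bounds the last expression by $O(d\log n+d^4\log^2(bd))$. We obtain the following.

\begin{theorem}\label{thm:optimal}
Let $\F$ be a set of at most $n$ real polynomials of degree at most $b$ in $d$ variables, and fix $\eps\in(0,1]$. There is an algebraic decision tree of depth $O(d\log n+d^4\log^2(bd))$ and degree $O((bd)^{1+\eps})$ that locates points in $\F$.
\end{theorem}

\noindent\textbf{Remark.}
An arrangement of $n\ge d$ hyperplanes in general position has $\binom nd\ge(n/d)^d$ vertices, and their sign vectors are distinct. Any tree that locates points in it has depth at least $d\log_3(n/d)$, whatever its degree. So the depth in Theorem~\ref{thm:optimal} is optimal, up to a constant factor, for $\log n\ge d^3\log^2(bd)$.

\section{Applications}\label{sec:app}

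As in~\cite{AAEZ}, a semi-algebraic set has \emph{complexity at most $b$} if it is defined by a Boolean combination of at most $b$ sign conditions on single polynomials, each of degree at most $b$.

\subsection{Point-enclosure queries}

Apply Theorem~\ref{thm:optimal} to the at most $bn$ polynomials that define $n$ given sets. The sets containing the query point are determined by the leaf that it reaches. The leaf can store their list, their number, or their total weight in any semigroup.

\begin{theorem}
Point-enclosure queries among $n$ semi-algebraic sets of complexity at most $b$ in $\RR^d$ can be answered by a tree of depth $O(d\log n+d^4\log^2(bd))$ and degree $O((bd)^{1+\eps})$.
\end{theorem}

\subsection{Ray shooting}

A ray is given by a point $x$ and a direction $u$ in $\RR^d$. For a set $S$, put $t_S=\inf\{t>0:x+tu\in S\}$. A query asks for a set that minimizes $t_S$, or for a report that the ray misses all the sets.

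For sets $S,S'$ of complexity at most $b$, the statements $t_S<\infty$ and $t_S\le t_{S'}$ are first-order formulas in the $2d$ free variables $(x,u)$. Each has $O(b)$ atoms of degree at most $2b$, and at most three quantified real variables. By quantifier elimination~\cite[Theorem~14.16]{BPR}, a formula with a bounded number of quantified variables, $\ell$ free variables, and $s\geq 2$ atoms of degree at most $t\geq2$ is equivalent to a quantifier-free formula with $(st)^{O(\ell)}$ atoms of degree $t^{O(1)}$. So the answer to a query is determined by the signs of $n^2b^{O(d)}$ polynomials of degree $b^{O(1)}$ on $\RR^{2d}$. Theorem~\ref{thm:optimal} gives the following.

\begin{theorem}
Ray-shooting queries among $n$ semi-algebraic sets of complexity at most $b$ in $\RR^d$ can be answered by a tree of depth $O(d\log n+d^4\log^2(bd))$ and degree $b^{O(1)}d^{1+\eps}$.
\end{theorem}

\subsection{Cuttings}

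The tree of Theorem~\ref{thm:partition} has $k^{O(d)}$ leaves. By Proposition~\ref{prop:MT}, the region of each leaf has $k^{O(d)}$ connected components. Taking these components as cells, we obtain the following.

\begin{theorem}
Given $n$ polynomials of degree at most $b$ on $\RR^d$ and $r\ge2$, there is a partition of $\RR^d$ into $(bdr)^{O(d)}$ connected semi-algebraic cells, each crossed by at most $n/r$ of the polynomials. Each cell is a component of a set defined by $O(d\log(bdr))$ equations and inequalities of degree $O(bdr)$.
\end{theorem}

\subsection{Nonlinear NP-hard problems}

The following is immediate from Theorem~\ref{thm:main}.

\begin{cor}\label{cor:NP}
Let $p$ be a polynomial. Suppose that, for every $d$, the answer to a problem on inputs in $\RR^d$ is determined by the signs of at most $2^{p(d)}$ polynomials of degree at most $p(d)$. Then the problem has algebraic decision trees whose depth and degree are both polynomial in $d$.
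\end{cor}

For example, the order type of $m$ vectors in $\RR^s$, with $2\le s\le m$, is the list of signs of at most $m^s$ determinants of degree $s$ in $ms$ variables. Theorem~\ref{thm:main} determines it with $O(m^3s^4\log s\log m)$ tests of degree $O(ms^2\log s)$. In particular this decides whether some $s$ of the vectors are linearly dependent, which is NP-hard when $s$ is part of the input~\cite{Khachiyan}. All three approaches described in the introduction give exponential depth or exponential degree for this problem when $m=2s$.

The corollary also applies to optimization over exponentially many candidates whose costs are polynomials of polynomial degree in the input, since the signs of all pairwise differences determine an optimal candidate. Finding a simplex of maximum volume spanned by given points is one such problem, with the squared volume as the cost. For all these problems, superpolynomial lower bounds on depth are impossible once tests of polynomial degree are allowed.

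\section{Conclusion}

We have shown that point location among algebraic hypersurfaces needs only polynomially many tests of polynomial degree, and that for large $n$ the information-theoretic depth is attainable with degree close to $bd$. Three questions remain.
\begin{itemize}
\item[(i)] Can the additive term in Theorem~\ref{thm:optimal} be removed, giving depth $O(d\log(bn))$ for all $n$ with tests of polynomial degree?
\item[(ii)] Linearization uses degree $b$ and exponential depth, and Theorem~\ref{thm:main} uses degree about $bd$ and polynomial depth. What is the exact trade-off in between?
\item[(iii)] Our star tests are sums of exponentially many squares. If the input polynomials have small arithmetic circuits, can the tests be chosen to have small circuits as well? This would give algebraic computation trees of polynomial depth; see~\cite{Koiran}.
\end{itemize}

\end{document}
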